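# Exactly uniform spanning trees from a contraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mądry, Straszak and Tarnawski proved that a uniformly random spanning tree of a connected graph with $m$ edges can be generated in expected time $\tilde O(m^{4/3})$. We give a short proof of the stronger bound $\tilde O(m)$, with exactly uniform output. We solve a contractive fixed-point equation with a random right-hand side, and the parities of its solution form a noisy copy of a random spanning tree. After $O(\log m)$ such copies, independent coin tosses produce the tree. The only nonelementary tool is a Laplacian solver, which the original proof also uses.

## 1. Introduction

### Previous results

Let $G$ be a connected graph with $n$ vertices and $m$ edges. The classical exact samplers use random walks and take expected time $O(mn)$ [1, 2, 3], or use determinants and take time $O(n^\omega)$ [4]. Kelner and Mądry [5] reached $\tilde O(m\sqrt n)$ by shortcutting the random walk with a Laplacian solver. An observation of Propp made their sampler exact (see [6]).

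The main theorem of Mądry, Straszak and Tarnawski [6] is that exact sampling is possible in expected time $\tilde O(m^{4/3})$. Besides the solver and shortcutting, their proof uses ball growing, approximate maximum flow, an embedding of the resistance metric, a multilevel graph decomposition, and cover-time estimates for subgraphs. Schild [7] improved the bound to $m^{1+o(1)}$ with a considerably more elaborate shortcutting scheme. His is the best bound for exact sampling that I know of.

Anari, Liu, Oveis Gharan, Vinzant and Vuong [8] sample within total variation distance $\varepsilon$ in time $O(m\log m\log(m/\varepsilon))$. Their algorithm is a simple edge-exchange walk implemented with link-cut trees. Its analysis rests on log-concave polynomials and the modified log-Sobolev inequality of Cryan, Guo and Mousa [9]. The sampler is approximate, so it does not give the theorem of [6]. The general conversion to exact sampling of Göbel, Liu, Manurangsi and Pappik [10] gives a bound of $\tilde O(mn)$ steps for this walk.

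### What is new

**Theorem.** *For every connected graph with $m$ edges, parallel edges allowed, an exactly uniform spanning tree can be generated in expected time $\tilde O(m)$. The algorithm makes $O(\log^2 m)$ calls to an approximate Laplacian solver in expectation.*

This contains the theorem of [6]. To my knowledge, it is also the first nearly linear bound for exact sampling. The proof uses no random walks, mixing estimates, graph decompositions or dynamic data structures. Its main new step is Lemma 2.

As in [6] and the solver literature, time counts arithmetic operations. The only randomness needed outside the solver is fair coin tosses.

### Borrowed ideas

Revealing a sample through repeated noisy observations is the idea of stochastic localization [11], which was used for approximate determinantal sampling in [12]. Lemma 1 is a form of the transfer-current theorem [13]. Maps of the form "identity plus contraction", with densities given by their Jacobians, appear in invertible residual networks [14]. Tilings of a torus by cells indexed by spanning trees appear in [15] and suggested Lemma 2. Raising the precision until a discrete decision is certain is the device of Propp used in [6]. The proof does not assume any of these results.

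## 2. Notation, tools and the algorithm

Delete any loops, and assume $m\ge2$. Let $E$ be the edge set, and fix a root vertex. Let $B$ be the $m\times(n-1)$ signed edge–vertex incidence matrix with the root's column removed. For positive edge weights $w$, put

$$
Z(w)=\sum_T\prod_{e\in T}w_e,\qquad \mu_w(T)=\frac{\prod_{e\in T}w_e}{Z(w)},
$$

where $T$ ranges over spanning trees. Also put

$$
A=\operatorname{diag}(\sqrt w)\,B,\qquad L=A^{\mathsf T}A,\qquad P=AL^{-1}A^{\mathsf T},\qquad R=2P-I.
$$

The reduced Laplacian $L$ is positive definite and weakly diagonally dominant. The matrix $P$ is an orthogonal projection, so $R$ preserves the Euclidean norm $\|\cdot\|$. Write $\|\phi\|_L=(\phi^{\mathsf T}L\phi)^{1/2}=\|A\phi\|$.

We use two known results.

**Matrix-tree theorem (Kirchhoff).** $\det L=Z(w)$.

**Laplacian solver (Spielman–Teng [16]; see [17] for a simple construction).** *There are a constant $c$ and a randomized algorithm with the following property. Its input is a symmetric, positive definite, weakly diagonally dominant matrix $L$ with $O(m)$ nonzero entries, a vector $b$, and $\varepsilon\in(0,\frac12)$. It runs in expected time $O(m\log^c m\,\log(1/\varepsilon))$. With probability at least $\frac12$, its output $\phi$ satisfies $\|\phi-L^{-1}b\|_L\le\varepsilon\|L^{-1}b\|_L$.*

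Fix $\lambda=3/5$. For real $s$, let $g(s)$ be the distance from $s$ to the nearest even integer. Thus $g$ is $1$-Lipschitz, has period $2$, and equals $|s|$ on $[-1,1]$. We apply $g$ to vectors coordinatewise.

> **Algorithm.** Start with $w_e=1$ for all $e$. In rounds $t=0,1,2,\dots$ do the following.
>
> 1. Form a set $S$ by including each edge $e$ independently with probability $w_e/(1+w_e)$. If $S$ is a spanning tree, output it and stop.
> 2. Draw $u$ uniformly from $[-1,1)^E$. With $R$ defined by the current weights, let $x$ be the solution of
> $$x=u-\lambda R\,g(x),$$
> and put $\sigma_e=(-1)^{\lfloor x_e\rfloor}$.
> 3. Replace each $w_e$ by $w_e4^{\sigma_e}$.

Section 3 identifies the law of $\sigma$. Section 4 shows that the output is uniform and arrives after $O(\log m)$ rounds in expectation. Section 5 computes $\sigma$ exactly from finitely many bits of $u$.

## 3. Step 2 produces a noisy spanning tree

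An *observation* of a spanning tree $T$ is a random vector $\sigma\in\{\pm1\}^E$ obtained as follows. Write $+1$ on the edges of $T$ and $-1$ on the other edges, then flip each sign independently with probability $1/5$. The probability of obtaining $\sigma$ is

$$
q(\sigma\mid T)=a(\sigma)\prod_{e\in T}4^{\sigma_e},\qquad\text{where}\quad a(\sigma)=\prod_{e\in E}\frac{1-\lambda\sigma_e}{2}.
$$

Let $\nu_w$ be the law of an observation of a tree drawn from $\mu_w$. Write $w4^\sigma$ for the weights $(w_e4^{\sigma_e})_{e\in E}$. The formula for $q$ gives

$$
\nu_w(\sigma)=a(\sigma)\frac{Z(w4^\sigma)}{Z(w)},\qquad
\mu_w(T)\,q(\sigma\mid T)=\nu_w(\sigma)\,\mu_{w4^\sigma}(T). \tag{1}
$$

So the conditional law of the tree, given the observation $\sigma$, is $\mu_{w4^\sigma}$. This explains Step 3.

**Lemma 1.** *For $\sigma\in\{\pm1\}^E$ and $D=\operatorname{diag}(\sigma)$, we have $\nu_w(\sigma)=2^{-m}\det(I+\lambda RD)$.*

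*Proof.* Let $H=(I+\lambda D)(I-\lambda D)^{-1}=\operatorname{diag}(4^{\sigma_e})$. Then

$$
I+\lambda RD=(I-\lambda D)+2\lambda PD=\bigl(I+P(H-I)\bigr)(I-\lambda D).
$$

The second factor has determinant $2^m a(\sigma)$. For the first factor, use $\det(I+XY)=\det(I+YX)$ and the matrix-tree theorem:

$$
\det\bigl(I+P(H-I)\bigr)=\det\bigl(I+L^{-1}A^{\mathsf T}(H-I)A\bigr)
=\frac{\det(A^{\mathsf T}HA)}{\det L}=\frac{Z(w4^\sigma)}{Z(w)}.
$$

Now compare with (1). ∎

We can sample from these determinants without computing any of them, because they are the Jacobians of a single piecewise linear bijection.

**Lemma 2.** *The equation in Step 2 has a unique solution $x$. The resulting sign vector has law $\nu_w$, and the fractional part of each $x_e$ is uniform on $[0,1)$.*

*Proof.* For every $u\in\mathbb R^E$, the map $y\mapsto u-\lambda Rg(y)$ is a contraction with ratio $\lambda$, so it has exactly one fixed point. Hence

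$$
F(y)=y+\lambda Rg(y)
$$

is a bijection of $\mathbb R^E$, and $x=F^{-1}(u)$. Since $g$ has period $2$, we have $F(y+z)=F(y)+z$ for every $z$ in the lattice $\Lambda=(2\mathbb Z)^E$.

Split $Q=[-1,1)^E$ into the $2^m$ unit cubes

$$
C_\sigma=\{y\in Q:\ (-1)^{\lfloor y_e\rfloor}=\sigma_e\text{ for all }e\}.
$$

On $C_\sigma$ we have $g(y)=Dy$ with $D=\operatorname{diag}(\sigma)$. So $F$ agrees there with the linear map $I+\lambda RD$.

Let $X\subseteq C_\sigma$ be measurable. The sets $F(X)+z=F(X+z)$, for $z\in\Lambda$, are pairwise disjoint because $F$ is injective. The cubes $Q-z$ partition $\mathbb R^E$. Therefore

$$
\begin{aligned}
\Pr[x\in X+\Lambda]
&=2^{-m}\sum_{z\in\Lambda}\operatorname{vol}\bigl((F(X)+z)\cap Q\bigr)\\
&=2^{-m}\operatorname{vol}F(X)\\
&=\nu_w(\sigma)\operatorname{vol}X,
\end{aligned}
$$

where the last equality is Lemma 1. Taking $X=C_\sigma$ shows that Step 2 produces $\sigma$ with probability $\nu_w(\sigma)$. Taking general $X$ shows that, given $\sigma$, the point $x$ reduced modulo $\Lambda$ is uniform on $C_\sigma$. Its fractional parts are therefore uniform. ∎

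## 4. The output is uniform

**Lemma 3.** *Let $N$ be the round in which the algorithm stops. Then $\Pr[N>t]\le m(4/5)^t$, and the output is an exactly uniform spanning tree.*

*Proof.* Consider the following experiment. Draw a hidden uniform spanning tree $T$. Run the algorithm without ever stopping, but replace Step 2 by a fresh observation of this same tree $T$. Let $w^t$ be the weights at the start of round $t$, and let $S^t$ be the set drawn in that round. The *history* is the list of sets and observations drawn so far.

Given the history before round $t$, the tree $T$ has law $\mu_{w^t}$. This holds for $t=0$. Drawing $S^t$ does not change the conditional law, since it uses only $w^t$ and fresh coins. By (1), the next observation $\sigma$ then has conditional law $\nu_{w^t}$, and it changes the conditional law of $T$ to $\mu_{w^t4^\sigma}=\mu_{w^{t+1}}$. This proves the claim by induction.

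By Lemma 2, the real Step 2 also produces a vector with law $\nu_{w^t}$. So the histories of the experiment and of the algorithm have the same law, and we may analyze the experiment. There, $N$ is the first $t$ for which $S^t$ is a spanning tree.

*Stopping time.* Condition on $T$. If $e\notin T$, then $\sqrt{w^t_e}$ is a product of $t$ independent factors, each with mean $\frac15\cdot2+\frac45\cdot\frac12=\frac45$. Hence

$$
\Pr[e\in S^t\mid T]=\mathbb E\Bigl[\frac{w_e^t}{1+w_e^t}\Bigm|T\Bigr]\le\mathbb E\Bigl[\sqrt{w_e^t}\Bigm|T\Bigr]=(4/5)^t.
$$

If $e\in T$, the same calculation with $1/w_e^t$ gives $\Pr[e\notin S^t\mid T]\le(4/5)^t$. A union bound gives

$$
\Pr[N>t]\le\Pr[S^t\ne T]\le m(4/5)^t.
$$

In particular, $N$ is finite almost surely.

*Law of the output.* Step 1 draws each set $S\subseteq E$ with probability proportional to $\prod_{e\in S}w_e^t$. So, given the history before round $t$ and the event $N=t$, the set $S^t$ has law $\mu_{w^t}$. Under the same conditioning, $T$ also has law $\mu_{w^t}$. Thus, for every spanning tree $T_0$,

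$$
\Pr[N=t,\ S^t=T_0]=\Pr[N=t,\ T=T_0].
$$

Summing over $t$ shows that the output $S^N$ has the same law as $T$, which is uniform. ∎

## 5. Exact implementation and running time

It remains to compute the integers $\lfloor x_e\rfloor$ without error. We iterate the contraction, check each answer of the solver, and raise the precision when a coordinate is too close to an integer.

**Lemma 4.** *In round $t$, the vector $\sigma$ of Step 2 can be computed exactly in expected time $O\bigl(m\,(t+\log m)\log^{c+1}m\bigr)$, with $O(\log m)$ solver calls in expectation.*

*Proof.* The weights are powers of $4$ in $[4^{-t},4^t]$, so $A$ is rational. Each coordinate of a vector $\phi$ is a signed sum of the coordinates of $B\phi$ along a path to the root. Since $n-1\le m$, Cauchy–Schwarz gives $\|\phi\|^2\le m^2\|B\phi\|^2$. Also $\|B\phi\|^2\le2m\|\phi\|^2$. So the eigenvalues of $L$ lie in $[1/\kappa,\kappa]$, where $\kappa=4^tm^2$.

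*(a) Computing $Pv$ within a guaranteed error $\eta\in(0,1)$, for $v\in[0,1]^E$.* Put $b=A^{\mathsf T}v$. For any $\phi$,

$$
\kappa^{-1}\|L\phi-b\|^2\ \le\ \|\phi-L^{-1}b\|_L^2=\|A\phi-Pv\|^2\ \le\ \kappa\|L\phi-b\|^2 .
$$

Call the solver with $\varepsilon=\eta/(\kappa m)$ repeatedly until its output passes the test $\kappa\|L\phi-b\|^2\le\eta^2$. Then return $A\phi$. By the right inequality, the error is always at most $\eta$.

We have $\|L^{-1}b\|_L=\|Pv\|\le\sqrt m$. So, by the left inequality, any output that meets the solver's guarantee passes the test. The expected number of calls is therefore at most two.

*(b) Computing $x$ within a guaranteed error $\delta\in(0,1)$.* Starting from $y=0$, iterate

$$
y\leftarrow u-\lambda\bigl(2Pg(y)-g(y)\bigr).
$$

In each iteration, truncate the binary expansion of $u$, evaluate $Pg(y)$ by (a), and round the result. Allow each of these three operations a Euclidean error of $\delta/20$. The total error per iteration is then at most $\delta/5$.

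The exact map is a contraction with ratio $\lambda$, and $\|x\|\le\|u\|+\|g(x)\|\le2\sqrt m$. So after $j$ iterations,

$$
\|y-x\|\le2\sqrt m\,\lambda^j+\frac{\delta/5}{1-\lambda}=2\sqrt m\,\lambda^j+\frac\delta2 .
$$

Thus $O(\log(m/\delta))$ iterations suffice. They read only $O(\log(m/\delta))$ bits of each $u_e$. We generate these bits when they are first needed, and keep them.

*(c) Determining the signs.* In stages $k=1,2,\dots$, run (b) with $\delta=2^{-k}/m$, always for the same $u$. Stop as soon as every $y_e$ is at distance greater than $\delta$ from the integers. At that point $\lfloor y_e\rfloor=\lfloor x_e\rfloor$ for all $e$, so $\sigma$ is known exactly.

If we do not stop at stage $k$, then some $x_e$ is within $2\delta$ of an integer. By Lemma 2, this event has probability at most $4m\delta=4\cdot2^{-k}$. So stage $k$ is reached with probability $O(2^{-k})$.

Whatever $u$ and the earlier stages were, stage $k$ makes $O(k+\log m)$ solver calls in expectation. Each call has $\log(1/\varepsilon)=O(k+t+\log m)$. The total expected time is therefore

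$$
\sum_{k\ge1}O(2^{-k})\,(k+\log m)(k+t+\log m)\,m\log^c m
=O\bigl(m\,(t+\log m)\log^{c+1}m\bigr).
$$

The expected number of calls is $\sum_{k\ge 1} O(2^{-k})(k+\log m)=O(\log m)$. ∎

**Proof of the Theorem.** The output is exactly uniform by Lemma 3.

Steps 1 and 3 take expected time $O(m)$ per round. Indeed, a coin with rational bias can be tossed by comparing fair bits with the binary expansion of the bias, which takes two bits on average. A graph search tests whether $S$ is a spanning tree.

Step 2 is executed in round $t$ only if $N>t$. By Lemmas 3 and 4, the total expected time is

$$
O(m)+\sum_{t\ge0}\min\{1,\ m(4/5)^t\}\cdot O\bigl(m\,(t+\log m)\log^{c+1}m\bigr)=O(m\log^{c+3}m).
$$

The expected number of solver calls is $\mathbb E[N]\cdot O(\log m)=O(\log^2m)$. ∎

**Remark on precision.** The reduction does not rely on arithmetic with long numbers. In stage $k$ of round $t$, the weights, the iterates and the solver inputs need only $O(k+t+\log m)$ bits per entry. Both $k$ and $t$ have exponentially decaying tails beyond $O(\log m)$.
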